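\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ind}{ind}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\et}{\quad\text{and}\quad}
\newcommand{\ur}{\mathbf{r}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\ux}{\mathbf{x}}
\newcommand{\uy}{\mathbf{y}}
\newcommand{\uxi}{\underline{\xi}}
\newcommand{\uXi}{\underline{\Xi}}
\numberwithin{equation}{section}

\begin{document}

\title[Rational approximation on curves of arbitrary degree]
{Rational approximation to real points on curves of arbitrary degree}
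\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The known general bounds for the uniform exponent of rational approximation to the points of a plane curve defined over $\bQ$ tend to the trivial bound $1$ as the degree grows. We prove a bound which does not depend on the curve: apart from Liouville points, every point $(\xi_1,\xi_2)$ of such a curve, with $1,\xi_1,\xi_2$ linearly independent over $\bQ$, has uniform exponent less than $0.99$. For a point which is not Liouville, a larger exponent therefore forces algebraic independence. The proof extends the many-variable method of Siegel and Schneider from algebraic points to points of any transcendence degree. It also gives a criterion of algebraic independence which requires only a fixed exponent of rational approximation.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

For a point $\uxi=(\xi_1,\dots,\xi_n)$ of $\bR^n$, we write $\lambda(\uxi)$ for its \emph{uniform exponent of rational approximation}. This is the least upper bound of the numbers $\lambda$ such that, for every large $X$, some non-zero point $(x_0,\dots,x_n)$ of $\bZ^{n+1}$ satisfies
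\[
 |x_0|\le X \et \max_{1\le i\le n}|x_0\xi_i-x_i|\le X^{-\lambda}.
\]
When $1,\xi_1,\dots,\xi_n$ are linearly independent over $\bQ$, it lies between $1/n$ and $1$. In \cite{Rconic}, D.~Roy raised the problem of finding its supremum $\lambda(\cC)$ over the points of this kind on a given algebraic curve $\cC$ defined over $\bQ$. The underlying question is how large $\lambda(\uxi)$ can be in transcendence degree one.

For the parabola, $\lambda(\cC)=(\sqrt5-1)/2\cong0.618$, by work of H.~Davenport and W.~M.~Schmidt \cite{DS} and of Roy \cite{Rcubic}. The same value holds for all conics \cite{Rconic}, and quadratic hypersurfaces are treated in \cite{KM,PR1}. Upper bounds for the curves $(\xi,\xi^2,\dots,\xi^n)$ may be found in \cite{PR2}. For the cubic $x_2=x_1^3$, S.~Lozier and Roy \cite{LR} proved that $\lambda(\cC)<0.704$. Recently N.~Moshchevitin \cite{M} obtained $\lambda(\cC)>0.548$ for this cubic, and $\lambda(\cC)>1/2$ for the graph of every rational polynomial of degree at least $3$.

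For a general plane curve of degree $d$, the available tool is Liouville's inequality. If the curve has finitely many rational points, it gives
\begin{equation}
\label{intro:eq:liouville}
 \lambda(\uxi)^2\le (d-1)\bigl(1-\lambda(\uxi)\bigr)
\end{equation}
(see the end of Section \ref{sec:curves}, and compare \cite{KM}). This is optimal for $d=2$, but becomes trivial as $d\to\infty$. To our knowledge, it was not known whether algebraic dependence as such, with no control on the degree, restricts $\lambda(\uxi)$. We show that it does, for the following class of points.

\begin{definition}
A point $\uxi\in\bR^n$ is of \emph{finite type} if there exist $c,\omega>0$ such that $|u_0+u_1\xi_1+\cdots+u_n\xi_n|\ge c\|\uu\|^{-\omega}$ for each non-zero $\uu=(u_0,\dots,u_n)\in\bZ^{n+1}$, where $\|\ \|$ is the maximum norm. The other points with $1,\xi_1,\dots,\xi_n$ linearly independent over $\bQ$ are called \emph{Liouville points}.
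\end{definition}

\begin{theorem}
\label{intro:thm:curves}
Let $n\ge2$, and let $\uxi\in\bR^n$ be a point of finite type whose coordinates generate a field of transcendence degree at most one over $\bQ$. Then
\[
 \lambda(\uxi)^2\le 82\bigl(1-\lambda(\uxi)\bigr),
\]
and in particular $\lambda(\uxi)<0.99$.
\end{theorem}

Thus the degree in \eqref{intro:eq:liouville} is replaced by an absolute constant, as in the passage from Liouville's theorem to Roth's. By a theorem of M.~Laurent \cite{La}, each number in $[1/2,1)$ is the uniform exponent of some point of finite type in $\bR^2$. Theorem \ref{intro:thm:curves} says that, from $0.99$ on, \emph{every} such point has algebraically independent coordinates.

The theorem has two limitations. The constant $82$ is presumably far from optimal. Moreover, our method does not cover Liouville points, so it does not bound $\lambda(\cC)$ itself. These exceptions are very special: on taking norms, one sees that each transcendental coordinate of a Liouville point of $\cC$ is a $U$-number in the sense of Mahler.

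The method applies in any transcendence degree. For $\ur\in\bQ^n$, let $H(\ur)$ be the norm of a primitive integer point proportional to $(1,\ur)$.

\begin{theorem}
\label{intro:thm:points}
Let $\uxi\in\bR^n$, let $t$ be the transcendence degree of $\bQ(\uxi)$, and let $V$ be the smallest algebraic subset of $\bC^n$ defined over $\bQ$ which contains $\uxi$. Let $(\ur_i)_{i\ge1}$ be a sequence in $\bQ^n\setminus V$.
\begin{itemize}
\item[(i)] Let $\mu,\rho>1$. If $\|\uxi-\ur_i\|\le H(\ur_i)^{-\mu}$ and $H(\ur_i)<H(\ur_{i+1})\le H(\ur_i)^\rho$ for each large $i$, then
\[
 \Bigl(\frac{\mu-1}{2}\Bigr)^{t+1}\le e\sqrt{t+1}\,\rho^{\,t}.
\]
\item[(ii)] Let $\delta>0$ and $\sigma>1$. If there are real numbers $H_i>1$ with $H(\ur_i)\le H_i$, $H_{i+1}\ge H_i^\sigma$ and $\|\uxi-\ur_i\|\le H_{i+1}^{-\delta}$ for each large $i$, then
\[
 \sigma\le e\sqrt{t+1}\,(1+1/\delta)^{t+1}.
\]
\end{itemize}
\end{theorem}

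For $t=0$, Part (i) is a weak form of the theorem of T.~Schneider \cite{Schn} which preceded Roth's. For $t\ge1$, it shows that the gaps between good approximations grow at least like $\mu^{1+1/t}$, whereas the elementary gap principle gives only $\rho\ge\mu-1$. Part (ii) is a criterion of algebraic independence. The classical criteria of this kind, due to Schmidt \cite{Sc}, A.~Durand \cite{Du} and P.~Bundschuh \cite{Bu}, rest on Liouville's inequality and so need approximations of unbounded exponent (see \cite{HKL} for recent work on series). Here a fixed exponent suffices. In the following example the sequence $(a_i)$ is arbitrary apart from its growth, so there is no functional equation as in Mahler's method.

\begin{cor}
\label{intro:cor}
Let $z_1,\dots,z_n$ be distinct positive rational numbers, and let $\sigma=3^{n+1}\sqrt n$. For any sequence of integers $a_i\ge2$ with $a_{i+1}\ge a_i^\sigma$ for all $i\ge1$, the numbers
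\[
 \prod_{i\ge1}\Bigl(1+\frac{z_1}{a_i}\Bigr),\ \dots,\ \prod_{i\ge1}\Bigl(1+\frac{z_n}{a_i}\Bigr)
\]
are algebraically independent over $\bQ$.
\end{cor}

All these results come from a single inequality. Its proof uses an auxiliary polynomial in $k$ groups of variables, one for each approximation, as introduced by C.~L.~Siegel \cite{Si} and Schneider \cite{Schn}. The vanishing conditions are counted by a large deviation estimate, in the spirit of \cite{FW}, and their proportion decreases exponentially with $k$. For an algebraic point, this absorbs the degree of the number field. For a transcendental point, that degree is replaced by a value of a Hilbert function, which increases exponentially with $k$. The key observation is that the first rate can exceed the second, while the degree of $V$ affects neither. To use this, we need a zero estimate in which the ratios between consecutive degrees stay bounded as $k\to\infty$. We obtain it by differentiating along a subvariety, an idea familiar from Faltings' product theorem \cite{F} and from \cite{EKL}.

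We state this inequality in Section \ref{sec:proj} and prove it in Section \ref{sec:main}. Theorem \ref{intro:thm:points} and its corollary follow in Section \ref{sec:points}. Theorem \ref{intro:thm:curves} is proved in Section \ref{sec:curves}, by applying the inequality simultaneously to the minimal points of $\uxi$ and to the lines joining them.

\section{The main result in projective form}
\label{sec:proj}

The class in projective space of a non-zero vector $\uy$ is denoted $[\uy]$. The \emph{height} $H(y)$ of $y\in\bP^n(\bQ)$ is the norm of its primitive integer representatives.

By a \emph{target} $A$ we mean a linear subvariety of some $\bP^n(\bC)$, of codimension $c$ with $1\le c\le n$, together with linear forms $L_1,\dots,L_c$ defining it. The coefficients of these forms are called the coefficients of $A$. We put $n(A)=n$, $c(A)=c$,
\[
 \dist([\uy],A)=\frac{\max_{1\le l\le c}|L_l(\uy)|}{\|\uy\|}
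 \et
 B(A)=\frac{n!}{(n-c)!}\Bigl(\frac ec\Bigr)^c.
\]
Thus $B(A)$ equals $e$ for a point of $\bP^1$, $2e$ for a line of $\bP^2$, and $e^2/2$ for a point of $\bP^2$. For a point of $\bP^n$, Stirling's inequality gives $B(A)\le e\sqrt n$.

A sequence $(y_\nu)$ in $\bP^n(\bQ)$ is \emph{generic} if each non-zero form with rational coefficients vanishes at $y_\nu$ for only finitely many $\nu$. The same then holds for forms with complex coefficients. A \emph{scale} is a sequence of real numbers $Q_\nu>1$ tending to infinity. We say that $(y_\nu)$ \emph{approximates $A$ with parameters $(h,q)$} in this scale if
\[
 H(y_\nu)\le Q_\nu^{h+o(1)} \et \dist(y_\nu,A)\le Q_\nu^{-q+o(1)}
 \qquad(\nu\to\infty).
\]

\begin{theorem}
\label{proj:thm}
Let $\cA$ be a finite set of targets whose coefficients generate a field of transcendence degree at most $t$ over $\bQ$. There is a constant $C$, depending only on $\cA$ and $t$, with the following property.

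Let $k\ge1$, let $A_1,\dots,A_k\in\cA$, let $h_1,\dots,h_k\ge0$ and let $0<q_0\le q_1\le\cdots\le q_k$. Suppose that, in a common scale, each $A_j$ is approximated with parameters $(h_j,q_j)$ by some generic sequence. Then
\begin{equation}
\label{proj:eq}
 \prod_{j=1}^k\frac1{B(A_j)}\Bigl(\frac{q_j}{h_j+q_{j-1}}\Bigr)^{c(A_j)}
 \le C\Bigl(\frac{k^2q_k}{q_0}\Bigr)^t.
\end{equation}
\end{theorem}

The $k$ sequences are only assumed to be generic one at a time, and may satisfy any algebraic relations among themselves. The degrees of the relations between the coefficients of the targets enter only through $C$. Since $C$ is independent of $k$, it will disappear in the applications when we take $k$-th roots and let $k\to\infty$.

\section{Proof of the main theorem}
\label{sec:main}

Consider $k$ groups of variables $\ux_j=(x_{j,0},\dots,x_{j,n_j})$ and real numbers $0<q_1\le\cdots\le q_k$. By a \emph{derivative} we mean a product $\Delta$ of operators $\partial/\partial x_{j,a}$. If it has order $m_j$ in $\ux_j$ for each $j$, its \emph{weight} is $w(\Delta)=m_1q_1+\cdots+m_kq_k$. For a non-zero polynomial $F$ and an irreducible subvariety $Z$ of $\prod_j\bC^{n_j+1}$, let $\ind_Z(F)$ be the least weight of a derivative $\Delta$ such that $\Delta F$ does not vanish identically on $Z$. We begin with the zero estimate.

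\begin{lemma}
\label{main:lemma:zero}
Suppose that the projection of $Z$ to each factor $\bC^{n_j+1}$ is dominant. If $F\neq0$ has degree at most $D_j$ in $\ux_j$ for each $j$, then
\[
 \ind_Z(F)\le\sum_{j=2}^kD_jq_{j-1}.
\]
\end{lemma}

\begin{proof}
We use induction on $k$. For $k=1$, the variety $Z$ is the whole space and the index is $0$. Let $k\ge2$ and $\tau=\ind_Z(F)$. Below, $\Delta'$ denotes a derivative in $\ux_1,\dots,\ux_{k-1}$, and $\Delta''$ a derivative of order $m$ in $\ux_k$. We claim that
\begin{equation}
\label{main:eq:claim}
 \Delta'\Delta''F \text{ vanishes on $Z$ whenever } w(\Delta')+mq_{k-1}<\tau.
\end{equation}

For $m=0$, this is the definition of $\tau$. Let $m\ge1$, assume the claim for $m-1$, and write $\Delta''=(\partial/\partial x_{k,a})\Delta''_0$ and $G=\Delta'\Delta''_0F$. Since $q_j\le q_{k-1}$ for $j<k$, the claim for $m-1$ shows that $G$ and all the $\partial G/\partial x_{j,b}$ with $j<k$ vanish on $Z$. The coordinates $x_{k,0},\dots,x_{k,n_k}$ are algebraically independent in the function field $\bC(Z)$. As the characteristic is zero, there is a $\bC$-derivation $\theta$ of this field with $\theta(x_{k,a})=1$ and $\theta(x_{k,b})=0$ for $b\ne a$. Applying $\theta$ to the relation $G=0$, we obtain in $\bC(Z)$
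\[
 \frac{\partial G}{\partial x_{k,a}}
 =-\sum_{j<k}\sum_b\theta(x_{j,b})\frac{\partial G}{\partial x_{j,b}}=0.
\]
This proves \eqref{main:eq:claim}.

Now suppose that $w(\Delta')<\tau-D_kq_{k-1}$, and let $(z',z'')\in Z$, with $z''$ in the last factor. By \eqref{main:eq:claim}, all derivatives of order at most $D_k$ of the polynomial $(\Delta'F)(z',\ux_k)$ vanish at $z''$, so this polynomial is zero. Let $F_0$ be a non-zero coefficient of $F$ viewed as a polynomial in $\ux_k$, and let $Z'$ be the closure of the projection of $Z$ to the first $k-1$ factors. We have shown that $\Delta'F_0$ vanishes on $Z'$. Hence $\ind_{Z'}(F_0)\ge\tau-D_kq_{k-1}$, and we conclude by the induction hypothesis applied to $F_0$ and $Z'$.
\end{proof}

Next we construct the auxiliary polynomial. For each target in $\cA$, complete its defining forms $L_1,\dots,L_c$ to a basis $L_1,\dots,L_{n+1}$ of the space of linear forms, by adding coordinate functions. Let $\Gamma$ be the finite set of all coefficients that occur when the coordinates are expressed in these bases. Let $E_N$ be the $\bQ$-vector space spanned by the products of at most $N$ elements of $\Gamma$. The ring $\bQ[\Gamma]$ has dimension at most $t$, so its Hilbert function satisfies
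\begin{equation}
\label{main:eq:hilbert}
 \dim_\bQ E_N\le C_0(N+1)^t\qquad(N\ge0)
\end{equation}
for a constant $C_0$ depending only on $\cA$.

Given $A_1,\dots,A_k\in\cA$, put $n_j=n(A_j)$ and $c_j=c(A_j)$, and write $L_{j,1},\dots,L_{j,n_j+1}$ for the basis attached to $A_j$, in the variables $\ux_j$. Each polynomial $F$ in $\ux_1,\dots,\ux_k$ is, in a unique way, a linear combination of monomials $\prod L_{j,l}^{i_{j,l}}$. To such a monomial we give the weight
\[
 \sum_{j=1}^k(i_{j,1}+\cdots+i_{j,c_j})\,q_j,
\]
and we denote by $v(F)$ the least weight of a monomial occurring in $F$, with $v(0)=\infty$. The operator $\partial/\partial x_{j,a}$ is a linear combination of the $\partial/\partial L_{j,l}$ with constant coefficients. Therefore
\begin{equation}
\label{main:eq:v}
 v(\Delta F)\ge v(F)-w(\Delta)
\end{equation}
for each derivative $\Delta$.

\begin{lemma}
\label{main:lemma:aux}
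Let $D_1,\dots,D_k\ge0$ be integers with sum $N$, and let $T\ge0$. Suppose that
\begin{equation}
\label{main:eq:count}
 C_0(N+1)^t\,e^T\prod_{j=1}^k\frac{n_j!}{(n_j-c_j)!}
 \Bigl(\frac{e^{q_j}}{q_j(D_j+1)}\Bigr)^{c_j}<1.
\end{equation}
Then there is a non-zero polynomial $F$ with integer coefficients, homogeneous of degree $D_j$ in $\ux_j$ for each $j$, such that $v(F)>T$.
\end{lemma}

\begin{proof}
The rational polynomials of this multidegree form a space of dimension $M=\prod_j\binom{D_j+n_j}{n_j}$. Let $M'$ be the number of monomials in the $L_{j,l}$ which have this multidegree and weight at most $T$. Then $M'\le\sum e^{T-w}$, the sum extending over all monomials of this multidegree, with $w$ denoting the weight. Once $i_{j,1},\dots,i_{j,c_j}$ are fixed, there are at most $\binom{D_j+n_j-c_j}{n_j-c_j}$ choices for the other exponents of the $j$-th group. Hence
\[
 M'\le e^T\prod_{j=1}^k\binom{D_j+n_j-c_j}{n_j-c_j}(1-e^{-q_j})^{-c_j}.
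\]
We have $1-e^{-q}\ge qe^{-q}$ for $q>0$, and
\[
 \binom{D+n-c}{n-c}\le\frac{n!}{(n-c)!}\,(D+1)^{-c}\binom{D+n}{n}.
\]
So \eqref{main:eq:count} implies that $C_0(N+1)^tM'<M$.

The coefficient in $F$ of a given monomial in the $L_{j,l}$ is a $\bQ$-linear function of $F$ with values in $E_N$. By \eqref{main:eq:hilbert}, the condition $v(F)>T$ thus amounts to fewer than $M$ homogeneous linear equations over $\bQ$. It has a non-zero solution, and we clear denominators.
\end{proof}

\begin{proof}[Proof of Theorem \ref{proj:thm}]
Let $n$ be the largest $n(A)$ for $A\in\cA$, and put $C=C_0(n+1)^te^n$. Suppose that \eqref{proj:eq} fails. Replacing the scale by one of its powers multiplies all the $h_j$ and $q_j$ by a common factor and does not affect \eqref{proj:eq}. So we may assume that $q_k=1/k$. Put
\[
 D_j=\Bigl\lfloor\frac{c_j}{h_j+q_{j-1}}\Bigr\rfloor
 \et T=c_1+\cdots+c_k.
\]
Then $\sum_jc_jq_j\le n$ and $N+1\le(n+1)k/q_0=(n+1)k^2q_k/q_0$. The left side of \eqref{main:eq:count} is therefore at most
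\[
 C\Bigl(\frac{k^2q_k}{q_0}\Bigr)^t\prod_{j=1}^kB(A_j)
 \Bigl(\frac{h_j+q_{j-1}}{q_j}\Bigr)^{c_j}<1.
\]
Fix a polynomial $F$ as in Lemma \ref{main:lemma:aux}. It satisfies
\begin{equation}
\label{main:eq:vF}
 v(F)>T\ge\sum_{j=1}^kD_j(h_j+q_{j-1}).
\end{equation}

Let $(y_{j,\nu})_\nu$ be the generic sequence approximating $A_j$, and put $y_\nu=(y_{1,\nu},\dots,y_{k,\nu})$. Among the Zariski closed subsets of $\prod_j\bP^{n_j}(\bC)$ which contain $y_\nu$ for infinitely many $\nu$, choose a minimal one $W$. It is irreducible. Its image in each factor is closed, hence equal to that factor by genericity. So the affine multicone $Z$ over $W$ is irreducible and satisfies the hypothesis of Lemma \ref{main:lemma:zero}. That lemma provides a derivative $\Delta$ with $w(\Delta)\le\sum_jD_jq_{j-1}$ such that $G=\Delta F$ does not vanish identically on $W$. By minimality of $W$, there are infinitely many $\nu$ such that $G$ does not vanish at $y_\nu$.

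Let $\uy_{j,\nu}$ be a primitive integer representative of $y_{j,\nu}$. The polynomial $G$ has integer coefficients and does not depend on $\nu$. Expanding it in the $L_{j,l}$, we find, for these $\nu$,
\[
 1\le|G(\uy_{1,\nu},\dots,\uy_{k,\nu})|
 \le Q_\nu^{D_1h_1+\cdots+D_kh_k-v(G)+o(1)}.
\]
However, \eqref{main:eq:v} and \eqref{main:eq:vF} give $v(G)>D_1h_1+\cdots+D_kh_k$. This is a contradiction for large $\nu$.
\end{proof}

\section{Proof of the criterion of algebraic independence}
\label{sec:points}

Let $\uxi$, $t$, $V$ and $(\ur_i)$ be as in Theorem \ref{intro:thm:points}. Both parts of that theorem derive from the next lemma.

\begin{lemma}
\label{points:lemma}
Let $(q_i)$ be an unbounded non-decreasing sequence of positive numbers such that $q_i/q_{i-1}$ is bounded. Suppose that $H(\ur_i)\le e^{h_i}$ and $\|\uxi-\ur_i\|\le e^{-q_i}$ for each large $i$. Then
\[
 \liminf_{i\to\infty}\Bigl(\frac{q_i}{h_i+q_{i-1}}\Bigr)^{t+1}
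 \Bigl(\frac{q_{i-1}}{q_i}\Bigr)^t\le e\sqrt{t+1}.
\]
\end{lemma}

\begin{proof}
Since $V\ne\bC^n$, we have $t<n$. We may assume that $\xi_1,\dots,\xi_t$ are algebraically independent. For $l>t$, let $f_l\in\bQ[x_1,\dots,x_t,x_l]$ be an irreducible polynomial vanishing at $\uxi$. As $\partial f_l/\partial x_l$ is not zero at $\uxi$, the common zero set of $f_{t+1},\dots,f_n$ is smooth of dimension $t$ at that point. It contains $V$, which has pure dimension $t$, so the two sets coincide near $\uxi$. Thus, for each large $i$, there is an index $l=l(i)$ with $f_l(\ur_i)\neq0$. Put
\[
 y_i=(1:r_{i,1}:\cdots:r_{i,t}:r_{i,l(i)})\in\bP^{t+1}(\bQ).
\]
This sequence is generic. Indeed, if an irreducible polynomial of $\bQ[x_1,\dots,x_t,x_l]$ vanished at $\ur_i$ for infinitely many $i$ with $l(i)=l$, it would vanish at $\uxi$. It would then be proportional to $f_l$, contrary to the choice of $l(i)$.

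Let $\cA$ consist of the points $(1:\xi_1:\cdots:\xi_t:\xi_l)$ with $l>t$, defined by forms with coefficients in $\bQ(\uxi)$. If the lemma is false, there is $\kappa>1$ such that the expression in its statement is at least $\kappa e\sqrt{t+1}$ for all large $i$. In particular $h_i\le q_i$ for these $i$. Fix $k$, and restrict $\nu$ to an infinite set on which, for $j=1,\dots,k$, the index $l(\nu+j)$ is constant and the ratios $h_{\nu+j}/q_\nu$ and $q_{\nu+j}/q_\nu$ have limits $h'_j$ and $q'_j$. In the scale $Q_\nu=e^{q_\nu}$, the sequence $(y_{\nu+j})_\nu$ approximates an element of $\cA$ with parameters $(h'_j,q'_j)$. Theorem \ref{proj:thm}, with $q'_0=1$, gives $\kappa^k\le Ck^{2t}$. This fails for large $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro:thm:points}]
For (i), take $h_i=\log H(\ur_i)$ and $q_i=\mu h_i$. Since $\ur_{i-1}\neq\ur_i$, we have
\[
 e^{-h_{i-1}-h_i}\le\|\ur_{i-1}-\ur_i\|\le2e^{-\mu h_{i-1}},
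\]
so that $h_i\ge(\mu-1)h_{i-1}-\log2$. For large $i$, this gives $(h_i+q_{i-1})/q_i\le2/(\mu-1)$, while $q_i/q_{i-1}\le\rho$. The lemma yields the assertion.

For (ii), take $h_i=\log H_i$ and $q_i=\delta h_{i+1}$. If $V$ is defined by integer polynomials of degree at most $d$, one of them is non-zero at $\ur_i$, and so $\|\uxi-\ur_i\|\gg H_i^{-d}$. Hence $h_{i+1}/h_i$ is bounded and the lemma applies. The expression in its statement equals $(1+1/\delta)^{-t-1}h_{i+1}/h_i$, and $h_{i+1}/h_i\ge\sigma$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{intro:cor}]
Denote the products by $\xi_1,\dots,\xi_n$, and suppose that they are algebraically dependent. Passing to a minimal dependent subfamily, we may assume that $t=n-1$, with $\sigma\ge3^{n+1}\sqrt n$. The rational polynomials vanishing at $\uxi$ are then the multiples of one irreducible polynomial $f$. Let $\ur_i$ be the point formed by the partial products up to the index $i$, and let $H_i=a_i^{3/2}$. Since $\sigma\ge9$, we have $H(\ur_i)\le a_i^{9/8+o(1)}$, and also $\|\uxi-\ur_i\|\ll1/a_{i+1}$. So the inequalities assumed in Theorem \ref{intro:thm:points}(ii) hold with $\delta=1/2$. As $\sigma>3^ne\sqrt n$, we reach a contradiction once we show that $f(\ur_i)\ne0$ for all large $i$.

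Write
\[
 f\bigl(x_1(1+z_1X),\dots,x_n(1+z_nX)\bigr)=\sum_{s\ge0}f_s(x_1,\dots,x_n)X^s,
\]
where $f_0=f$ and $\deg f_s\le\deg f$. If every $f_s$ were a constant multiple of $f$, the polynomial $\prod_l(1+z_lX)^{i_l}$ would be the same for all monomials $\prod_lx_l^{i_l}$ occurring in $f$. As the $z_l$ are distinct and non-zero, $f$ would be a monomial, which is impossible since all $\xi_l$ are positive. So there is a least $m\ge1$ such that $f$ does not divide $f_m$, and $b=f_m(\uxi)$ is not zero. Substituting $\ur_i$ and $X=1/a_{i+1}$, we get
\[
 f(\ur_{i+1})=\bigl(1+O(a_{i+1}^{-1})\bigr)f(\ur_i)+(b+o(1))\,a_{i+1}^{-m}.
\]
If $f(\ur_i)=0$ for some large $i$, then iterating this relation and passing to the limit gives $|f(\uxi)|\ge|b|a_{i+1}^{-m}/2$, whereas $f(\uxi)=0$.
\end{proof}

\section{Proof of the theorem on curves}
\label{sec:curves}

Let $\uxi$ be as in Theorem \ref{intro:thm:curves}. The point $(\xi_1,\xi_2)$ satisfies the same hypotheses and has $\lambda(\xi_1,\xi_2)\ge\lambda(\uxi)$, so we assume that $n=2$. Put $\sigma=82$ and suppose that the conclusion fails. We can then choose $\lambda$ with
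\[
 0<\lambda<\lambda(\uxi)\le1 \et \frac{\lambda^2}{1-\lambda}>\sigma.
\]
Put $\uXi=(1,\xi_1,\xi_2)$, $\Xi=[\uXi]$ and $L(\ux)=\|\ux-x_0\uXi\|$ for $\ux=(x_0,x_1,x_2)\in\bZ^3$. In this section, implied constants are independent of the indices $i$ and $r$.

We use the \emph{minimal points} of $\uxi$ (see \cite[\S3]{DS} or \cite[\S3]{Rconic}). These are primitive points $\ux_i\in\bZ^3$ whose first coordinates $X_i$ are positive and strictly increasing, and which satisfy $L(\ux_{i+1})<L(\ux_i)\le X_{i+1}^{-\lambda}$ for each large $i$. Any two of them are linearly independent, and $[\ux_i]$ tends to $\Xi$. Since $\uXi$ lies in no rational plane, there are infinitely many indices $i_1<i_2<\cdots$ at which $\ux_{i-1},\ux_i,\ux_{i+1}$ are linearly independent. We list all of these, and put
\[
 \uy_r=\ux_{i_r},\qquad Y_r=X_{i_r},\qquad P_r=1/L(\uy_r).
\]
The points $\ux_i$ with $i_r\le i\le i_{r+1}$ span a plane of $\bR^3$. Let $\uu_r$ be a primitive integer vector orthogonal to it. Thus $[\uu_r]$ represents the line through $[\uy_r]$ and $[\uy_{r+1}]$, and $[\uu_{r-1}]\ne[\uu_r]$.

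\begin{lemma}
\label{curves:lemma:est}
There is a constant $\rho\ge\sigma$ such that, for each large $r$,
\[
 \max\{\|\uy_r\|,\|\uu_r\|\}\le P_r^{1/\sigma},\qquad
 |\uu_r\cdot\uXi|\le P_{r+1}^{-1},\qquad
 P_r^\sigma\le P_{r+1}\le P_r^\rho.
\]
Moreover $\|\uu_r\|\to\infty$.
\end{lemma}

\begin{proof}
Put $U_r=\|\uu_r\|$ and $i=i_r$. As $\ux_i\wedge\ux_{i+1}$ is a non-zero integer multiple of $\uu_r$, we have $1\le U_r\ll X_{i+1}/P_r$. Since $X_{i+1}^\lambda\le P_r$ and $X_{i+1}\le Y_{r+1}$, this gives
\begin{equation}
\label{curves:eq:U}
 U_r\ll P_r^{(1-\lambda)/\lambda},\qquad
 U_r\ll Y_{r+1}^{1-\lambda},\qquad
 P_r\ll Y_{r+1}.
\end{equation}
Similarly, $\uu_{r-1}\wedge\uu_r$ is a non-zero integer multiple of $\uy_r$, so $Y_r\ll U_{r-1}U_r\ll Y_r^{1-\lambda}U_r$. Hence $U_r\to\infty$ and
\begin{equation}
\label{curves:eq:Y}
 \|\uy_r\|\ll Y_r\ll U_r^{1/\lambda}\ll P_r^{(1-\lambda)/\lambda^2}.
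\end{equation}
By the choice of $\lambda$, this proves the first inequality of the lemma and, together with $P_r\ll Y_{r+1}$, the bound $P_r^\sigma\le P_{r+1}$. Next, $\uu_r\cdot\uy_{r+1}=0$ and \eqref{curves:eq:U} imply
\[
 |\uu_r\cdot\uXi|\le2U_rL(\uy_{r+1})/Y_{r+1}\le P_{r+1}^{-1}
\]
for large $r$. Finally, since $\uxi$ is of finite type, this yields $P_{r+1}\ll U_r^\omega\le P_r^{\omega/\sigma}$ for some $\omega>0$. We take $\rho=\max\{\omega,\sigma\}$.
\end{proof}

The first inequality and Roth's theorem show that $\xi_1$ is transcendental. So $\bQ(\uxi)$ has transcendence degree one, and $\Xi$ lies on a unique curve $\cC\subset\bP^2(\bC)$ defined and irreducible over $\bQ$. We shall use two standard facts about a plane curve defined over $\bQ$: its singular points are algebraic, and so are the flexes of its non-linear components. In particular $\cC$ is smooth at $\Xi$. Let $\Xi^*\in\bP^2(\bR)$ represent its tangent line there. This point is defined over $\bQ(\uxi)$.

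The plan is to apply Theorem \ref{proj:thm} to the points $[\uy_r]$, which approximate $\Xi$, alternating with the points $[\uu_r]$, which approximate the line
\[
 \Lambda=\{[\uu]\in\bP^2(\bC)\,;\,\uu\cdot\uXi=0\}.
\]
Neither sequence need be generic. The next two lemmas provide substitutes.

\begin{lemma}
\label{curves:lemma:z}
Put $z_r=[\uy_r]$ if $[\uy_r]\notin\cC$, and $z_r=[\uu_r]$ otherwise. Then the sequence $(z_r)$ is generic. Moreover $\dist(z_r,\Xi)\ll P_r^{-1}$ in the first case, and $\dist(z_r,\Xi^*)\ll P_r^{-1}$ in the second.
\end{lemma}

\begin{proof}
A non-algebraic point lies on at most one $\bQ$-irreducible curve. Consequently, if a sequence of rational points avoids a curve defined over $\bQ$ and converges to a non-algebraic point of that curve, then it is generic. This settles the indices $r$ with $[\uy_r]\notin\cC$.

Suppose that $[\uy_r]\in\cC$ for infinitely many $r$. The component of $\cC$ through $\Xi$ then contains infinitely many rational points. It is not a line, because $\Xi$ lies on no rational line. Hence $\Xi$ is not a flex. Moreover $\Xi^*$ is not algebraic, since an algebraic line meets this component only in algebraic points. So $\Xi^*$ is a smooth point of the dual curve $\cC^*$, which is defined over $\bQ$.

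Choose real affine coordinates $(x,y)$ centered at $\uxi$ in which $\cC$ is locally given by $y=ax^2+O(x^3)$, with $a\ne0$. The lines near the tangent have equations $y=mx+b$, and $(m,b)$ are affine coordinates centered at $\Xi^*$. The tangent at the point of abscissa $x$ has $m=2ax+O(x^2)$ and $b=-ax^2+O(x^3)$. So, near $\Xi^*$, the curve $\cC^*$ is given by
\begin{equation}
\label{curves:eq:dual}
 b=-m^2/(4a)+O(m^3).
\end{equation}
Let $r$ be large with $[\uy_r]\in\cC$, and let $s$ be the abscissa of this point. Then $|s|\asymp1/(Y_rP_r)$, so that $P_r^{-2}\ll|s|\ll P_r^{-1}$. Both coordinates of $[\uy_{r+1}]$ are $O(P_{r+1}^{-1})$, hence $O(|s|^3)$. The line joining these two points therefore has $m=as+O(s^2)$ and $b=O(|s|^3)$. It follows that $\dist([\uu_r],\Xi^*)\ll P_r^{-1}$ and, by \eqref{curves:eq:dual}, that $[\uu_r]\notin\cC^*$. By the first remark, these points also form a generic sequence.
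\end{proof}

\begin{lemma}
\label{curves:lemma:v}
Let $\cD\subset\bP^2(\bC)$ be a possibly reducible curve defined over $\bQ$. There is a finite set $S\subset\bP^1(\bC)$ of points algebraic over $\bQ(\uxi)$ and, for each large $r$ with $[\uu_r]\in\cD$, a point $v_r\in\bP^1(\bQ)$ such that
\[
 H(v_r)\ll P_r^{1/\sigma}
 \et
 \min_{A\in S}\dist(v_r,A)\ll P_{r+1}^{-1/2}.
\]
Each point of $\bP^1(\bQ)$ is equal to $v_r$ for only finitely many $r$.
\end{lemma}

\begin{proof}
The line $\Lambda$ is not defined over $\overline\bQ$, so it is not a component of $\cD$. Thus $\cD\cap\Lambda$ is a finite set of points, algebraic over $\bQ(\uxi)$. Consider a branch of $\cD$ at one of these points $\beta$. If the branch is not tangent to $\Lambda$, its points $u$ near $\beta$ satisfy $\dist(u,\beta)\ll\dist(u,\Lambda)$. If it is tangent to $\Lambda$, then it does not lie on a line, and $\beta$ is not algebraic, because the tangents to $\cD$ at an algebraic point are algebraic. So $\beta$ is a smooth point and not a flex, and $\dist(u,\beta)^2\ll\dist(u,\Lambda)$ on the branch.

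By compactness of $\cD$ and Lemma \ref{curves:lemma:est}, each $[\uu_r]\in\cD$ is therefore at distance $O(P_{r+1}^{-1/2})$ from a point of $\cD\cap\Lambda$. Let $\pi\colon\cD\to\bP^1$ be a linear projection, defined over $\bQ$, from a rational point outside $\cD$. It is Lipschitz, has finite fibers, and satisfies $H(\pi(u))\ll H(u)$ at rational points. We take $S=\pi(\cD\cap\Lambda)$ and $v_r=\pi([\uu_r])$. The last assertion holds since $\|\uu_r\|\to\infty$.
\end{proof}

There may be infinitely many curves which each contain infinitely many $[\uu_r]$, whereas the set of targets must be finite and independent of $k$. We deal with this by discarding a small proportion of the indices.

\begin{proof}[Proof of Theorem \ref{intro:thm:curves}]
Since $\sigma^2=6724$ and $4e^3(\sigma+1)<6669$, we have
\[
 \kappa:=\frac{\sigma^2}{4e^3(\sigma+1)}>1.
\]
Choose $\epsilon>0$ with $\rho^\epsilon<\kappa$. Enumerate the $\bQ$-irreducible curves of $\bP^2$, let $\cD_m$ be the union of the first $m$ of them, and let $R_m$ be the set of indices $r$ with $[\uu_r]\in\cD_m$. The upper asymptotic densities $\bar d(R_m)$ form a bounded non-decreasing sequence. Fix $m$ such that $\bar d(R_\nu)<\bar d(R_m)+\epsilon$ for all $\nu\ge m$. Then $R_\nu\setminus R_m$ has lower density less than $\epsilon$ for all $\nu\ge m$.

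Let $\cA$ consist of $\Xi$, $\Xi^*$, $\Lambda$, and the points of the set $S$ attached to $\cD_m$ by Lemma \ref{curves:lemma:v}, with defining forms whose coefficients are algebraic over $\bQ(\uxi)$. Let $C$ be the constant of Theorem \ref{proj:thm} for this set and $t=1$.

Now fix $k\ge1$. For each $\nu\ge m$, the bound on the lower density provides an integer $r_\nu\ge\nu$ such that at most $\epsilon k$ of the integers $r_\nu+1,\dots,r_\nu+k$ lie in $R_\nu\setminus R_m$. Put $Q_\nu=P_{r_\nu+1}$. By Lemma \ref{curves:lemma:est}, after restricting $\nu$ to an infinite set, the limits
\[
 p_j=\lim_{\nu\to\infty}\frac{\log P_{r_\nu+j}}{\log Q_\nu}\qquad(1\le j\le k+1)
\]
exist, with $p_1=1$ and $\sigma\le p_{j+1}/p_j\le\rho$. We may also assume that, for each $j\le k$, the targets given by Lemmas \ref{curves:lemma:z} and \ref{curves:lemma:v} at the index $r_\nu+j$ do not depend on $\nu$, and that one of the following holds for all $\nu$:
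\[
 \text{(a) } r_\nu+j\notin R_\nu,\qquad
 \text{(b) } r_\nu+j\in R_m,\qquad
 \text{(c) } r_\nu+j\in R_\nu\setminus R_m.
\]
Case (c) occurs for at most $\epsilon k$ values of $j$.

We form a list of generic sequences by taking, for $j=1,\dots,k$ in turn, the following one or two entries.
\begin{itemize}
\item First, $(z_{r_\nu+j})_\nu$. It approximates $\Xi$ or $\Xi^*$ with parameters $(p_j/\sigma,\,p_j)$.
\item Second, $([\uu_{r_\nu+j}])_\nu$ in case (a), or $(v_{r_\nu+j})_\nu$ in case (b). The former is generic because its $\nu$-th term avoids $\cD_\nu$, and the latter by Lemma \ref{curves:lemma:v}. They approximate respectively $\Lambda$ and a point of $S$, with parameters $(p_j/\sigma,\,p_{j+1}/\sigma)$. In case (c), this entry is omitted.
\end{itemize}
The second entry uses only part of the available precision, in order to leave room for the entry that follows. The list has at most $2k$ entries. Their second parameters are non-decreasing and lie between $p_1$ and $p_{k+1}/\sigma$. We apply Theorem \ref{proj:thm} to this list, with $q_0=p_1/\sigma$. The right side of \eqref{proj:eq} is at most $4Ck^2p_{k+1}/p_1$.

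On the left side, the first entry for $j$ is preceded by a value of $q$ not exceeding $p_j/\sigma$. It thus contributes a factor at least
\[
 \frac2{e^2}\Bigl(\frac{p_j}{2p_j/\sigma}\Bigr)^2=\frac{\sigma^2}{2e^2}.
\]
The second entry, when present, contributes at least
\[
 \frac1{2e}\cdot\frac{p_{j+1}/\sigma}{p_j/\sigma+p_j}
 =\frac1{2e(\sigma+1)}\cdot\frac{p_{j+1}}{p_j}.
\]
The last quantity is at most $\rho$, so each omission costs at most a factor $\rho$. Altogether,
\[
 \kappa^k\rho^{-\epsilon k}\,\frac{p_{k+1}}{p_1}\le4Ck^2\,\frac{p_{k+1}}{p_1}.
\]
Since $\kappa\rho^{-\epsilon}>1$ and $C$ is independent of $k$, this is impossible for large $k$.
\end{proof}

The hypothesis of finite type served only to give the bound $P_{r+1}\le P_r^\rho$. In particular \eqref{curves:eq:Y} holds without it, for any $\lambda$ with $0<\lambda<\lambda(\uxi)$. If $\Xi$ lies on a curve with finitely many rational points, defined by an integer form $\varphi$ of degree $d$, then combining \eqref{curves:eq:Y} with $1\le|\varphi(\uy_r)|\ll Y_r^{d-1}/P_r$ gives \eqref{intro:eq:liouville}. It remains open whether Theorem \ref{intro:thm:curves} extends to Liouville points, and whether some plane curve has $\lambda(\cC)>(\sqrt5-1)/2$.

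\end{document}
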